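# Exact asymptotics for the tail of the branching random walk local time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(x)$ count all visits to $x$ by a critical branching random walk on $\mathbb Z^d$. We find an asymptotic equivalent for $\mathbb P(L(0)\ge n)$ in every dimension. For $d=4$ it is a constant multiple of $n^{7/4}\exp(-\pi\sqrt{2n}/\sigma)$, where $\sigma^2$ is the offspring variance. This holds under a stretched-exponential moment condition that is optimal up to its endpoint.

## 1 Introduction

Angel, Hutchcroft and Járai [1] proved that, for offspring laws with an exponential moment, the probability that a critical branching random walk visits the origin at least $n$ times is $\Theta(n^{-2/(4-d)})$ for $d\le3$, $\exp[-\Theta(\sqrt n)]$ for $d=4$, and $\exp[-\Theta(n)]$ for $d\ge5$. We sharpen each estimate to an asymptotic equivalence.

**Theorem 1.1.** *Consider a branching random walk on $\mathbb Z^d$, started from one particle at the origin, whose offspring distribution $\mu$ has mean $1$ and variance $\sigma^2\in(0,\infty)$. The following hold as $n\to\infty$.*

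*(a) If $d\le3$, then*
$$
\mathbb P(L(0)\ge n)\sim\begin{cases}\Gamma(1/3)^{-1}\,(3/(2\sigma^2))^{1/3}\,n^{-2/3}&d=1\\ \pi^{-1}\,n^{-1}&d=2\\ 27\sigma^2(4\pi^2)^{-1}\,n^{-2}&d=3.\end{cases}
$$

*(b) There is an absolute constant $A>0$ such that if $d=4$ and $\sum_k\mu(k)e^{\beta\sqrt k}<\infty$ for some $\beta>\beta_*:=\pi\sqrt{2g_0}/\sigma$, then*
$$
\mathbb P(L(0)\ge n)\sim A\,\sigma^{-11/2}e^{\pi^2(2g_0+1)/(4\sigma^2)}\;n^{7/4}\exp\Big[-\frac{\pi\sqrt{2n}}{\sigma}\Big].
$$

*(c) If $d\ge5$ and $\mu$ is steep, then $\mathbb P(L(0)\ge n)\sim Cn^{-3/2}e^{-cn}$ for some $C,c>0$ depending on $\mu$ and $d$.*

Here $g_0$ is the expected number of returns of simple random walk to its starting point. We call $\mu$ **steep** if its generating function $f$ satisfies $f'(s)\to\infty$ as $s$ increases to the radius of convergence $\rho$. Finitely supported, Poisson and geometric laws are steep. The symbols $\preceq$, $\asymp$ and $O(\cdot)$ hide constants depending only on $\mu$ and $d$. We write $|x|$ for the Euclidean norm and $\langle x\rangle=|x|\vee1$.

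Asselah and Schapira [2] extended the estimates of [1] to balls by probabilistic methods, again with unspecified constants. Both papers need a third moment when $d=3$ and an exponential moment when $d=4$. Chen and Lin [5] found the limit law of $L(x)$ conditioned to be positive, and Lai [8] gave two-sided bounds for joint tails.

The closest earlier work is by Berestycki, Hutchcroft and Jego [3]. They computed the exact exponent for the number of *pioneers* of four-dimensional branching Brownian motion on a ball, discovered a phase transition in it, and obtained partial analogues for the local time of branching random walk. The rate in (b) is the one their result suggests. Our second theorem proves their transition for the local time, with prefactors on both sides of it.

**Theorem 1.2.** *Under the hypotheses of Theorem 1.1(b), set $\kappa=4\sigma^2/\pi^2$ and $\ell=\sqrt{n/(2\kappa)}$.*

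*(a) Uniformly in $x\in\mathbb Z^4$ as $n\to\infty$,*
$$
\frac{\mathbb P(L(x)\ge n)}{\mathbb P(L(0)\ge n)}=\Big(1-\frac{\log\langle x\rangle}{\ell}\Big)_+^2+o(1).
$$

*(b) There is a positive real-analytic function $a$ on $(0,2)$, depending on $\mu$, such that if $|x|\to\infty$ and $p=n/(\kappa\log^2|x|)$ stays in a compact subset of $(0,2)$, then*
$$
\mathbb P(L(x)\ge n)\sim\kappa\,a(p)\,|x|^{-2-p}(\log|x|)^{p-1}.
$$

Thus $\mathbb P(L(x)\ge p\kappa\log^2|x|)$ equals $|x|^{-2-p+o(1)}$ for $p\le2$ and $|x|^{-2\sqrt{2p}+o(1)}$ for $p\ge2$. The case $p=2$ follows by monotonicity.

In four dimensions we continue the Laplace transform of $L(0)$ analytically and extract an exponentially small term from a radial ODE. The same ODE is analysed in [3], where its asymptotic series is shown to diverge. That such a divergence forces an exponentially small term is a classical principle of asymptotics beyond all orders [7]. Our main task is to carry this term through to the lattice.

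**Remark 1.3.** The threshold $\beta_*$ cannot be lowered. If the root has $k$ children, then $L(0)-1$ is a sum of $k$ i.i.d. variables of mean $g_0$. Hence $\mathbb P(L(0)\ge(1-\varepsilon)g_0k)\ge\mu(k)/2$ for large $k$. The conclusion of (b) therefore implies $\sum_k\mu(k)e^{\beta\sqrt k}<\infty$ for every $\beta<\beta_*$. We do not treat the endpoint.

**Remark 1.4.** Steepness is stronger than having an exponential moment, and (c) can fail under the weaker assumption (Remark 4.2). We do not determine the asymptotics for non-steep laws when $d\ge5$.

## 2 Background

### 2.1 Branching random walk

Each particle is replaced by a $\mu$-distributed number of children, which take independent simple random walk steps. Let $\mathbb P_x$ be the law started from $x$, and write $L=L(0)$. By symmetry, $L$ under $\mathbb P_x$ has the law of $L(x)$ under $\mathbb P_0$.

Let $P$ be the transition operator of the walk, and put $\psi(v)=f(1-v)-1+v$. For $\operatorname{Re}\lambda\ge0$, let $u_\lambda(x)=1-\mathbb E_xe^{-\lambda L}$. This tends to $0$ as $x\to\infty$, because the genealogical tree is finite. Conditioning on the first generation gives $1-u_\lambda=e^{-\lambda\delta_0}f(1-Pu_\lambda)$, that is,
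$$
(I-P)u_\lambda+\psi(Pu_\lambda)=\theta\delta_0,\qquad\theta=(1-e^{-\lambda})f(1-Pu_\lambda(0)).\tag{2.1}
$$

Let $N$ count the non-root particles at $0$ that have no non-root ancestor at $0$. Put $\varphi(s)=\mathbb E_0s^N$, $\varphi_x(s)=\mathbb E_xs^N$ for $x\ne0$, and $\varphi_0(s)=s$. Then $f(P\varphi_\cdot(x))$ equals $\varphi_x$ for $x\neq0$ and $\varphi$ for $x=0$.

Under $\mathbb P_0$, the variable $L$ is the total progeny of a Galton–Watson process with offspring variable $N$. So $F=\mathbb E_0e^{-\lambda L}$ satisfies
$$
F=e^{-\lambda}\varphi(F),\qquad u_\lambda(x)=1-\varphi_x(F).\tag{2.2}
$$
Each of the events $N=0$, $N=1$ and $N\ge2$ has positive probability.

### 2.2 Random walk estimates

We use the local central limit theorem and the Gaussian upper bound for the transition probabilities $p_k$ [9]. For $d\ge3$, the Green function $G(x)=\sum_kp_k(0,x)$ satisfies
$$
G(x)=a_d|x|^{2-d}+O(|x|^{-d}),\qquad a_3=\frac3{2\pi},\quad a_4=\frac2{\pi^2}\tag{2.3}
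$$
by [9, Theorem 4.3.1]. Put $g=PG=G-\delta_0$, so that $g_0=g(0)=\max g$, and put $\mathfrak h=G/G(0)$. Then $\varphi_x'(1)=\mathfrak h(x)$ and $\varphi'(1)=1-1/G(0)<1$.

Throughout, $r=\langle x\rangle$ and $t=\log r$ are regarded as functions of $x$.

## 3 Low dimensions

Here $d\le3$, and we prove Theorem 1.1(a) by Tauberian arguments. Let $\lambda\downarrow0$, and write $u=u_\lambda$ and $v=Pu$. We have $\theta\sim\lambda$, and the natural length scale is $R=\theta^{-1/(4-d)}$. The function
$$
\chi(v)=\psi(v)/v^2=\int_0^1(1-s)f''(1-sv)\,ds
$$
decreases from $\sigma^2/2$ to $\mu(0)>0$ on $[0,1]$.

**Lemma 3.1.** *We have $R^2u(x)\preceq\Lambda(r/R)$, where $\Lambda(y)=\min\{|y|^{-(d-1)/2},|y|^{-2}\}$. Moreover, $R^2u(x)\to U(y)$ whenever $x/R\to y\ne0$ (and also for $y=0$ if $d=1$). Here $U$ is the unique distributional solution of*
$$
\tfrac1{2d}\Delta U=\tfrac{\sigma^2}2U^2-\delta_0,\qquad0\le U\preceq\Lambda.\tag{3.1}
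$$

*Proof.* Suppose $C\ge1$ and $u-Cr^{-2}$ has a positive maximum at $x$. Then $x\ne0$, and there $v\ge u>Cr^{-2}$. Hence
$$
\mu(0)C^2r^{-4}\le\psi(v)=(P-I)u\le C(P-I)r^{-2}\preceq Cr^{-4}.
$$
This is impossible for large $C$, so $u\preceq r^{-2}$. By Kolmogorov's estimate, the process survives $R^2$ generations with probability $O(R^{-2})$. So we also have $u(x)\le\lambda\sum_{k\le R^2}p_k(0,x)+O(R^{-2})$. These two bounds give the first claim.

Let $G_R=\sum_k(1-R^{-2})^kp_k(0,\cdot)$. Equation (2.1) is equivalent to
$$
R^2u=R^{d-2}G_R+R^{-d}\,(R^{d-2}G_R)*S_R,\qquad S_R=R^2v-R^4\psi(v).\tag{3.2}
$$
On scale $R$, the kernel $R^{d-2}G_R$ converges to the kernel $k$ of $(1-\frac1{2d}\Delta)^{-1}$, and it is dominated by a multiple of $\Lambda(y)e^{-c|y|}$. The source $S_R$ is dominated by a multiple of $\Lambda+\Lambda^2$, which is locally integrable.

Along any subsequence on which the source converges weakly, (3.2) gives the asserted pointwise convergence to some $U$. The limiting source is then $U-\frac{\sigma^2}2U^2$, so $U$ solves (3.1).

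The difference $D$ of two solutions $U,U'$ satisfies $\Delta D=d\sigma^2(U+U')D\in L^1_{\rm loc}$. By Kato's inequality, $|D|$ is subharmonic. It vanishes at infinity, so $D=0$. ∎

We use Karamata's Tauberian theorem and the monotone density theorem [4, §1.7], together with the following consequence. If $\xi\ge0$ is nonincreasing with Laplace transform $\hat\xi$, and $c>0$, then
$$
\hat\xi(\lambda)-\hat\xi(a\lambda)\to c\log a\ \text{ for all }a>1\quad\Longrightarrow\quad\xi(s)\sim c/s.\tag{3.3}
$$
Indeed, convexity gives $-\hat\xi'(\lambda)\sim c/\lambda$. Hence $\int_0^Ts\xi(s)\,ds\sim cT$, and monotonicity finishes the argument.

*Proof of Theorem 1.1(a).* **Dimension 1.** The solution of (3.1) is $6\sigma^{-2}(|y|+(12/\sigma^2)^{1/3})^{-2}$. Thus $u(0)\sim(3/(2\sigma^2))^{1/3}\lambda^{2/3}$, and Karamata's theorem applies.

**Dimension 2.** Now $R^2=1/\theta$, and $\Lambda^3$ is locally integrable. So (3.2) gives
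$$
u(0)/\theta=G_R(0)+\int k\,\big(U-\tfrac{\sigma^2}2U^2\big)+o(1).
$$
Since $p_{2j}(0,0)=1/(\pi j)+O(j^{-2})$ and $\theta/\lambda=1+O(\lambda^{3/4})$, we get $u(0)/\lambda=\pi^{-1}\log(1/\lambda)+\text{const}+o(1)$. Apply (3.3) to $\xi(s)=\mathbb P_0(L>s)$.

**Dimension 3.** Now $R=1/\theta$ and $u=\theta G-G*\psi(v)$. By Lemma 3.1,
$$
0\le\theta g-v=g*\psi(v)\preceq R^{-2}\log(2+R/r).
$$
Also $0\le\psi(\theta g)-\psi(v)\le\sigma^2\theta g\,(\theta g-v)$. It follows that
$$
\theta^{-2}\sum_xG\,\psi(v)=J(\theta)+\text{const}+o(1),\qquad J(\theta)=\sum_{|x|\le1/\theta}G\,g^2\chi(\theta g).
$$
Indeed, the difference between the two sums is a Riemann sum on scale $R$, whose integrand converges pointwise. It is dominated by a multiple of $|y|^{-2}\log(2+1/|y|)$ for $|y|\le1$, and of $|y|^{-5}$ for $|y|>1$.

Fix $a>1$. The shell $1/(a\theta)<|x|\le1/\theta$ contributes $c\log a+o(1)$ to $J(\theta)-J(a\theta)$, where $c=\frac{\sigma^2}2\cdot4\pi a_3^3=27\sigma^2/(4\pi^2)$. Group the remaining terms according to $a^{-j-1}<g\le a^{-j}$. The sum of $Gg^2$ over each group is at most a constant $C_a$. So these terms contribute at most
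$$
C_a\sum_{j\ge-j_0}\big[\chi(\theta a^{-j-1})-\chi(\theta a^{1-j})\big]\longrightarrow0,
$$
where $j_0$ is fixed and the sum telescopes. Hence $J(\theta)-J(a\theta)\to c\log a$.

Finally, $\theta=\lambda-(g_0+\frac12)\lambda^2+o(\lambda^2)$, and $J$ is monotone and $O(\log(1/\theta))$. Therefore $\lambda^{-2}(\lambda G(0)-u(0))=J(\lambda)+\text{const}+o(1)$. The left side is the Laplace transform of $\xi(s)=\mathbb E_0(L-s)_+$. By (3.3), $\xi(s)\sim c/s$, and the monotone density theorem gives $\mathbb P_0(L>s)\sim c/s^2$. ∎

## 4 High dimensions

Let $d\ge5$ and let $\mu$ be steep. Since $N\le L$, the radius of convergence $s_*$ of $\varphi$ exceeds $1$ by [1, Theorem 1.1]. The work lies in showing that $N$ can be exponentially tilted to have mean one.

**Proposition 4.1.** *There is $s_0\in(1,s_*)$ with $s_0\varphi'(s_0)=\varphi(s_0)$.*

*Proof of Theorem 1.1(c).* Dwass's formula says that $\mathbb P_0(L=n)=n^{-1}\mathbb P(N_1+\dots+N_n=n-1)$, where the $N_i$ are independent copies of $N$. Tilting by $s_0^N$ gives an aperiodic law with mean $1$ and finite positive variance. The local central limit theorem then gives
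$$
\mathbb P_0(L=n)\sim C'n^{-3/2}(\varphi(s_0)/s_0)^n.
$$
Since $\varphi(s)/s$ strictly decreases on $[1,s_0]$, we have $\varphi(s_0)<s_0$. Now sum over $n$. ∎

The next proof uses a discrete form of the Crandall–Rabinowitz estimates for stable solutions [6].

*Proof of Proposition 4.1.* Suppose not. Then $\sum_{k\ge2}(k-1)\mathbb P_0(N=k)s^k<\mathbb P_0(N=0)$ on $[1,s_*)$. Hence $s_*<\infty$ and $\varphi'(s_*)<\infty$. We will continue $\varphi$ analytically past $s_*$, which contradicts Pringsheim's theorem.

Put
$$
y(x)=\varphi_x(s_*)-1,\quad m(x)=\varphi_x'(s_*),\quad v=Py,\quad\omega(v)=f(1+v)-1-v,\quad V=\omega'(v).
$$
Off the origin,
$$
y=v+\omega(v),\qquad m=(1+V)Pm.
$$
By irreducibility, these quantities are all finite and $m>0$. For $x\ne0$ we have $Pm(x)\ge m(x)/(2d)^2$, so $V$ is bounded. Steepness then gives $1+\sup v<\rho$. In particular $V\asymp v\asymp y$ off the origin.

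**Step 1: $y\in\ell^{7/3}$.** Define $y_k$ like $y$, but counting only particles in generations at most $k$. These functions are finitely supported and increase to $y$. Since $\omega(a)\le a\omega'(a)/2$ for $a\ge0$, we have $y_k\le y_{k+1}\le(1+V/2)Py_k$ off the origin. That is,
$$
(I-P)y_k\le\tfrac V{2+V}\,y_k.
$$

For finitely supported real $\xi$, the arithmetic–geometric mean inequality gives
$$
\sum_x\xi^2\,\frac{(I-P)m}m\le\langle\xi,(I-P)\xi\rangle.
$$
For $\gamma>1/2$, Cauchy–Schwarz gives $(a^\gamma-b^\gamma)^2\le c_\gamma(a-b)(a^{2\gamma-1}-b^{2\gamma-1})$, where $c_\gamma=\gamma^2/(2\gamma-1)$. Taking $\xi=y_k^\gamma$ and combining these three inequalities, we get
$$
\sup_k\sum_{x\ne0}\Big(\frac V{1+V}-c_\gamma\frac V{2+V}\Big)y_k^{2\gamma}<\infty.
$$
With $\gamma=1$, the bracket is comparable to $y$. So $y\in\ell^3$, and $V\to0$ at infinity. With $\gamma=2/3$ we have $c_\gamma=4/3$, and the bracket is at least $V/6$ outside a finite set. So $y\in\ell^{7/3}$.

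**Step 2: continuation.** Let $G^\circ$ be the Green operator of the walk killed at $0$. Since $G\in\ell^{7/4}$, Young's inequality shows that $G^\circ$ maps $\ell^{7/6}$ boundedly to $\ell^{7/3}$. By the maximum principle, $y_s=\varphi_\cdot(s)-1$ solves
$$
y_s=(s-1)\mathfrak h+G^\circ\omega(Py_s),\qquad1\le s\le s_*.\tag{4.1}
$$
By dominated convergence, $y_s\to y$ in $\ell^{7/3}$ as $s\uparrow s_*$.

The right side of (4.1) is holomorphic near $(s_*,y)$. Its derivative in $y$ is $\mathcal A=G^\circ VP$, which has norm $O(\|V\|_{7/3})$. Truncating $V$, we can write $\mathcal A$ as a finite-rank operator plus an operator of arbitrarily small norm, so it is compact. Also $m\ge\mathfrak h+\mathcal Am$, so $\sum_j\mathcal A^j\mathfrak h$ converges pointwise.

Suppose $\xi=\mathcal A\xi$ in $\ell^{7/3}$. The same decomposition gives $|\xi|\le C\mathfrak h+\mathcal A'|\xi|$ with $0\le\mathcal A'\le\mathcal A$ and $\|\mathcal A'\|<1$. Thus $|\xi|\le C\sum_j\mathcal A^j\mathfrak h$, and so
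$$
|\xi|\le\mathcal A^i|\xi|\le C\sum_{j\ge i}\mathcal A^j\mathfrak h\to0\quad\text{as }i\to\infty.
$$
Hence $I-\mathcal A$ is invertible. The implicit function theorem continues $y_s$ past $s_*$, and with it $\varphi(s)=f(1+Py_s(0))$. ∎

**Remark 4.2.** Take a critical $\mu$ with $\rho=1+\varepsilon$ and $f''(\rho)\le2$, for instance a small perturbation of binary branching. For $1\le s<s_*$, finiteness of $\varphi(s)$ forces $Py_s\le\varepsilon$, so $s-1=O(\varepsilon)$, with constants depending only on $d$. Since $G*G^2\preceq G$, induction on generations gives $y_s\le2(s-1)\mathfrak h$, and then $\varphi'_x(s)\le(1+O(\varepsilon))\mathfrak h(x)$. For small $\varepsilon$, it follows that $s\varphi'(s)$ is bounded away from $1$. By (2.2), the derivative of $\mathbb E_0z^L$ then stays bounded up to its radius of convergence. This is incompatible with the conclusion of Theorem 1.1(c).

## 5 The critical dimension

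Let $d=4$ and write $\pi_n(x)=\mathbb P_x(L=n)$. Theorems 1.1(b) and 1.2 will follow by summing the next result.

**Proposition 5.1.** *Assume the hypotheses of Theorem 1.1(b). There are absolute constants $S<0$ and $\gamma\in\mathbb R$ such that, with $b=\gamma+(g_0+\frac12)/\kappa$,*
$$
\pi_n(x)=\frac{|S|e^{2b}}{\sqrt{8\pi}\,\sigma^2\kappa}\,\ell^{5/2}e^{-4\ell}\big[(1-t/\ell)_+^2+o(1)\big]\tag{5.1}
$$
*uniformly in $x$. In the regime of Theorem 1.2(b), for a positive real-analytic function $a$,*
$$
\pi_n(x)\sim a(p)\,r^{-2-p}\,t^{p-2}.\tag{5.2}
$$

Here is the idea. The function $2\sigma^2u_\lambda$ is close to $r^{-2}h(\tau+t)$, where $h''-2h'=2h^2$ and $\tau\approx1/(\kappa\lambda)$. The tail of $L$ is determined by the imaginary part of $u_\lambda$ near the negative real axis, which is exponentially small in $1/|\lambda|$. To isolate it, we subtract a second lattice function that is holomorphic across this axis and real on it. The subtracted function makes a negligible contribution to the inversion integral, and the difference can be computed with small relative error.

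### 5.1 Truncation and stability

Fix constants $\pi\sqrt2/\sigma<c_1<c_2<\beta/\sqrt{g_0}$, and note that $4\ell=\pi\sqrt{2n}/\sigma$. Let $\mu_n$ agree with $\mu$ on $[2,n/g_0]$ and vanish above $n/g_0$. Choose $\mu_n(0)$ and $\mu_n(1)$ so that $\mu_n$ is a probability measure with mean $1$, which is possible for large $n$. Then
$$
\psi_n(v)=\sum_{k\le n/g_0}\mu(k)\big[(1-v)^k-1+kv\big].
$$

For $|1-v|\le1$ we have $|\psi-\psi_n|\le\varepsilon_n|v|^2$, where $\varepsilon_n=\sum_{k>n/g_0}k^2\mu(k)\preceq e^{-c_2\sqrt n}$. Let $\lambda\in i[-\pi,\pi]$, and let $D$ be the difference between the functions $u_\lambda$ for $\mu$ and for $\mu_n$. Generating functions of mean-one laws are $1$-Lipschitz on the unit disc, and $|Pu_\lambda|\le\pi g$. Hence $|D|\le P|D|+\pi^2\varepsilon_ng^2$, and so $|D|\preceq\varepsilon_nG*g^2$.

By Fourier inversion, replacing $\mu$ by $\mu_n$ changes $\pi_n(x)$ by
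$$
O\big(r^{-2}(1+t)e^{-c_2\sqrt n}\big).\tag{5.3}
$$
It changes $\sigma^2$ by $O(\varepsilon_n)$. Neither change affects (5.1) or (5.2). **From now until (5.12) we work with $\mu_n$, drop the subscript, and keep all constants uniform in $n$.**

By the moment assumption, the first four derivatives of $\psi$ are uniformly bounded on
$$
\mathbb D=\{v:|1-v|\le\exp(c_2g_0n^{-1/2})\}.
$$
So on $\mathbb D$ we have $\psi(v)=\frac{\sigma^2}2v^2+v^3\chi_3(v)$, with $\chi_3$ bounded and Lipschitz. Extend $\psi$ to $\mathbb C$ by composing $\chi_3$ with the nearest-point projection onto $\mathbb D$. Put $\Psi(V)=2\sigma^2\psi(V/2\sigma^2)$. Then
$$
\Psi(V)=\tfrac14V^2+\Psi_3(V),\qquad|\Psi_3(V)-\Psi_3(V')|\preceq(|V|+|V'|)^2|V-V'|
$$
on bounded sets, with $\Psi_3(0)=0$. For $U=2\sigma^2u_\lambda$, equation (2.1) reads $\mathcal F_\lambda(U)=0$, where
$$
\mathcal F_\lambda(U)=(I-P)U+\Psi(PU)-(1-e^{-\lambda})\big[2\sigma^2-PU(0)+\Psi(PU(0))\big]\delta_0.
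$$

Define $\|\xi\|_\alpha=\sup_xr^\alpha|\xi(x)|$ and $\mathcal K\xi=G*\xi-(\sum\xi)G$.

**Lemma 5.2.** *For each fixed $\alpha\in(2,3)$ we have $\|\mathcal K\xi\|_\alpha\preceq\|\xi\|_{\alpha+2}$. Moreover, there is $\varepsilon_0>0$ such that if $|\lambda|,\|U\|_2,\|\tilde U\|_2\le\varepsilon_0$, then*
$$
\|U-\tilde U\|_{1/2}\preceq\|\mathcal F_\lambda(U)-\mathcal F_\lambda(\tilde U)\|_{5/2}.
$$

*Proof.* For the first claim, use $|G(x-y)-G(x)|\preceq\langle y\rangle r^{-3}$ when $|y|\le|x|/2$, and bound the two terms separately otherwise.

For the second, $D=U-\tilde U$ equals $G*(I-P)D$, so $\|D\|_{1/2}\preceq\|(I-P)D\|_{5/2}$. The other terms of $\mathcal F_\lambda(U)-\mathcal F_\lambda(\tilde U)$ have $\|\cdot\|_{5/2}$-norm $O(\varepsilon_0\|D\|_{1/2})$ and can be absorbed. ∎

### 5.2 The radial equation

On $\mathbb R^4\setminus\{0\}$ we have $\Delta[r^{-2}\xi(t)]=r^{-4}(\xi''-2\xi')$. So the continuum equation $\frac18\Delta U=\frac14U^2$ becomes $h''-2h'=2h^2$.

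**Lemma 5.3.** *For some $\tau_0$, the equation $h''-2h'=2h^2$ has a holomorphic solution on $\{|\tau|>\tau_0,\ -\pi/8<\arg\tau<9\pi/8\}$ which satisfies, at infinity,*
$$
h\sim\tau^{-1},\qquad h'=-h^2+O(|\tau|^{-3}),\qquad h(w+\log w-i\pi)=w^{-1}+O(|w|^{-3}).
$$
*Let $h^*(\tau)=\overline{h(\bar\tau)}$. There is a real $S\ne0$ such that, as $\operatorname{Re}\tau\to-\infty$ in any horizontal strip,*
$$
h(\tau)-h^*(\tau)=2iS\tau^2e^{2\tau}\big(1+O(|\tau|^{-1/2})\big).
$$

*Proof.* We seek $h=1/w$ with $dw/d\tau=B(w)$. The equation becomes
$$
B'=2-2/B+2B/w.\tag{5.4}
$$
With $B=1+y$, this is $y'=2y+Q(w,y)$, where $Q=2(1+y)/w-2y^2/(1+y)$. For $|\alpha|\le7\pi/8$, consider on the half-plane $\operatorname{Re}(we^{-i\alpha})>w_0$ the equation
$$
y(w)=-\int_0^{\infty e^{i\alpha/2}}e^{-2s}Q(w+s,y(w+s))\,ds.
$$
The ray stays in the half-plane, and $|w|\le(1+|s|)|w+s|$. So, for suitable $C$ and large $w_0$, the right side is a contraction in the supremum metric on holomorphic functions with $|y|\le C/|w|$.

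Any bounded small solution of the ODE on such a ray satisfies the integral equation there. Hence the solutions for nearby $\alpha$ agree. They glue to a solution on a sector $|\arg w|<5\pi/4$, $|w|>w_1$, of the Riemann surface of the logarithm, with $B(\bar w)=\overline{B(w)}$. Cauchy's estimate gives $y'=O(|w|^{-2})$, whence $B=1-1/w+O(|w|^{-2})$.

Let $T(w)=w+\log w+O(1/|w|)$ be a primitive of $1/B$, and put $T_\pm=T\mp i\pi$. For large $\tau$ in the stated sector, the equation $T_+(w)=\tau$ has a unique solution $w(\tau)=\tau+O(\log|\tau|)$, again by contraction. Then $h=1/w(\tau)$ has the first three properties. The function $h^*$ arises in the same way from $T_-$.

Near the negative axis, let $B_\pm$ be the branches with $\arg w$ near $\pm\pi$, and use the corresponding branches of $T_\pm$. By (5.4),
$$
(B_+-B_-)'=\Big(\frac2{B_+B_-}+\frac2w\Big)(B_+-B_-)=\Big(2+\frac6w+O(|w|^{-2})\Big)(B_+-B_-).
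$$
So $B_+-B_-=S_1w^6e^{2w}(1+O(1/|w|))$ for a constant $S_1$.

If $S_1=0$, then $B$ is single-valued and bounded near infinity. It then has a convergent expansion $\sum_kb_k(-w)^{-k}$ with $b_0=1$. But (5.4) gives
$$
b_{k+1}=\frac{k+4}4\sum_{i+j=k}b_ib_j\ge\frac{k+4}4\,b_k,
$$
so the series diverges. Hence $S_1\ne0$.

Integrating from $-\infty$ gives $T_+-T_-=-\frac12S_1w^6e^{2w}(1+O(1/|w|))$. Comparing the inverse functions gives
$$
h-h^*=-\tfrac12S_1w^4e^{2w}(1+O(1/|w|)),\qquad w=w(\tau).
$$
Now use $e^{2\tau}=w^2e^{2w}(1+O(1/|w|))$ and $w=\tau+O(\log|\tau|)$. The constant $S$ is real because $h-h^*$ is purely imaginary for real $\tau$. ∎

We next build a real profile that follows $h$ far to the left and is holomorphic in a whole strip. Let $K>\tau_0+10$ be a large constant, to be fixed below. The entire function
$$
\Xi(s)=\pi^{-1/2}\int_0^\infty ye^{-(s-y)^2}dy
$$
satisfies $\Xi(s)-\Xi(-s)=s$. It also satisfies $|\Xi(s)|\le C_Ke^{-(\operatorname{Re}s)^2}$ when $\operatorname{Re}s\le0$ and $|\operatorname{Im}s|<5K$. So on the strip $|\operatorname{Im}s|<5K$, the map $\Phi(s)=s-\Xi(s+M)$ stays within a distance depending only on $K$ of $\min\{\operatorname{Re}s,-M\}$. For large $M$ we may therefore define
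$$
h_0=\tfrac12(h+h^*)\circ\Phi
$$
on this strip. It is real on the real axis and bounded by $2/K$. It differs from $\frac12(h+h^*)$ by $O(e^{3\operatorname{Re}s})$ as $\operatorname{Re}s\to-\infty$. On $K<\operatorname{Im}s<5K$, Lemma 5.3 gives
$$
q(s):=e^{-2s}(h-h_0)(s)=iS(\operatorname{Re}s)_-^2+O\big(1+(\operatorname{Re}s)_-^{3/2}\big).\tag{5.5}
$$

### 5.3 From the radial equation to the lattice

Let $\mathcal R$ be the set of $\lambda\ne0$ with $|\operatorname{Re}\lambda|\le c_1n^{-1/2}$ and $|\operatorname{Im}\lambda|\le n^{-1/5}$. Write $\zeta=1/(\kappa\lambda)$, and set
$$
\Omega=\{\lambda\in\mathcal R:\operatorname{Im}\zeta\ge3K\},\qquad\Omega_0=\{\lambda\in\mathcal R:|\operatorname{Im}\zeta|\le3K,\ \operatorname{Re}\zeta<0\}.
$$

**Lemma 5.4.** *For large $n$ there are functions $U_\lambda$ and $U^0_\lambda$ on $\mathbb Z^4$, depending holomorphically on $\lambda$ near $\Omega$ and $\Omega_0$ respectively, with $\|U_\lambda\|_2,\|U^0_\lambda\|_2\le\varepsilon_0$ and the following properties.*

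1. *$U_\lambda=2\sigma^2u_\lambda$ when $\operatorname{Re}\lambda\ge0$.*
2. *$U^0_\lambda$ is real when $\lambda$ is real.*
3. *On $\Omega\cap\Omega_0$, for some $\tau=\zeta+b+\log(-\zeta)+O(1/|\zeta|)$,*
$$
U_\lambda-U_\lambda^0=e^{2\tau}\big[q(\tau+t)+O(|\tau|^{3/2}r^{-1/2})\big].\tag{5.6}
$$

*Proof.* We treat two cases together. Either $H=h$ and $\operatorname{Im}\tau>2K$, or $H=h_0$, $|\operatorname{Im}\tau|<4K$ and $\operatorname{Re}\tau<0$. In both cases $|\tau|$ is large.

Put $H_\tau=H(\tau+\cdot)$ and $\eta=H(\tau)$, so that $|\eta|\asymp1/|\tau|$. For complex $s$ within distance $2$ of $[0,\infty)$, we have $|H_\tau(s)|\le2/K$ and
$$
|H_\tau(s)|\preceq|\eta|(1+|s|),\qquad H_\tau(s)=\eta-\eta^2s+O\big(|\eta|^3(1+|s|)^5\big).\tag{5.7}
$$
The second estimate comes from integrating $H_\tau'+H_\tau^2=O(|\eta|^3(1+|s|)^3)$.

**Step 1: construction.** Define the discretisation error
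$$
\mathcal E\xi=(I-P)[r^{-2}\xi(t)]+\tfrac18r^{-4}(\xi''-2\xi')(t).
$$
For holomorphic $\xi$, Taylor's formula and Cauchy's estimates give
$$
|\mathcal E\xi|\preceq r^{-6}\sup_{|s-t|\le2}|\xi(s)|,\qquad|(I-P)[r^{-2}\xi(t)]|\preceq r^{-4}\sup_{|s-t|\le2}|\xi(s)|.\tag{5.8}
$$
Let $W=r^{-2}H_\tau(t)$, and consider the equation
$$
e=-\mathcal KE_H(e),\qquad E_H(e)=\mathcal EH_\tau+\Psi(PW+Pe)-\tfrac14W^2.\tag{5.9}
$$
By (5.7) and (5.8), $\|E_H(0)\|_{9/2}\preceq|\eta|$. On the ball $\|e\|_{5/2}\le1/K$, the map $E_H$ is Lipschitz into $\|\cdot\|_{9/2}$, with constant $C/K$ for some $C$ independent of $K$.

Fix $K$ so large that $\mathcal KE_H$ is a contraction and $3/K\le\varepsilon_0$. For large $|\tau|$ there is then a unique solution $e$ in this ball, and $\|e\|_{5/2}\preceq|\eta|$. With $U=W+e$ and $\Theta=\sum_xE_H(e)$, we have $\|U\|_2\le\varepsilon_0$ and
$$
(I-P)U+\Psi(PU)=\Theta\delta_0+\tfrac18r^{-4}(2H^2+2H'-H'')(\tau+t).\tag{5.10}
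$$
Define $\lambda(\tau)$, near zero, by
$$
(1-e^{-\lambda})\big[2\sigma^2-PU(0)+\Psi(PU(0))\big]=\Theta.
$$
When $H=h$, the last term of (5.10) vanishes, so $\mathcal F_{\lambda(\tau)}(U)=0$.

**Step 2: expansion in $\eta$.** Define
$$
E_1=\mathcal E1,\qquad U_1=r^{-2}-\mathcal KE_1,\qquad E_2=-\mathcal Et+\tfrac14\big[(PU_1)^2-r^{-4}\big],\qquad U_2=-tr^{-2}-\mathcal KE_2,
$$
and put $\Theta_i=\sum E_i$. None of these depends on $\mu$ or $H$.

Substituting (5.7) in (5.9) gives $E_H(e)=\eta E_1+O(|\eta|^2)$ in $\|\cdot\|_{4.4}$. Hence $e=-\eta\mathcal KE_1+O(|\eta|^2)$ in $\|\cdot\|_{2.4}$. A second substitution gives $E_H(e)=\eta E_1+\eta^2E_2+O(|\eta|^3)$ in $\|\cdot\|_{4.3}$. Thus, uniformly in $x$,
$$
U=\eta U_1+\eta^2U_2+O(|\eta|^3),\qquad\Theta=\eta\Theta_1+\eta^2\Theta_2+O(|\eta|^3).
$$

The definitions give $(I-P)U_1=\Theta_1\delta_0$ and $(I-P)U_2=\Theta_2\delta_0-\frac14(PU_1)^2$. Hence $U_1=\Theta_1G$, which forces $\Theta_1=\pi^2/2$ by (2.3). Also $U_2=\Theta_2G-\frac14\Theta_1^2\,G*g^2$.

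Set $\gamma=\Theta_2/\Theta_1$, $\theta=\Theta/(2\sigma^2)$ and $v=PU/(2\sigma^2)$. We obtain
$$
\kappa\theta=\eta+\gamma\eta^2+O(|\eta|^3),\qquad v=\theta g-\tfrac{\sigma^2}2\theta^2\,g*g^2+O(|\eta|^3),
$$
and $\lambda(\tau)=\theta+(g_0+\frac12)\theta^2+O(|\eta|^3)$. In particular,
$$
\frac1{\kappa\lambda(\tau)}=\frac1\eta-b+O(|\eta|).\tag{5.11}
$$

**Step 3: holomorphy and change of parameter.** With $\lambda=\lambda(\tau)$, Step 2 gives
$$
\log(1-v)=-\lambda g+\lambda^2\big[(g_0+\tfrac12)g-\tfrac12g^2+\tfrac{\sigma^2}2g*g^2\big]+O(|\lambda|^3).
$$
The bracket is nonnegative and bounded, and $\operatorname{Re}(\lambda^2)\le(\operatorname{Re}\lambda)^2$. So if $\lambda(\tau)$ is within $n^{-0.51}$ of $\mathcal R$, then $\log|1-v|\le(c_1+o(1))g_0n^{-1/2}$ uniformly in $x$. All values of $v$ then lie in a compact subset of the interior of $\mathbb D$, where $\psi$ is holomorphic. By the implicit function theorem applied to (5.9), $U$ and $\lambda(\tau)$ are holomorphic near every such $\tau$.

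Write $\tau=w+\log(-w)$. By Lemma 5.3 and (5.11), in both cases
$$
1/(\kappa\lambda(\tau))=w-b+O(1/|w|).
$$
Given $\lambda$ near $\Omega$ (respectively $\Omega_0$), consider the disc $|w-\zeta-b|\le n^{-1/8}$. On it the error term above is $O(n^{-1/5})$. Also $|\lambda(\tau)-\lambda|\preceq n^{-1/8-2/5}=o(n^{-0.51})$, so $\lambda(\tau)$ is holomorphic there.

By Rouché's theorem, $\lambda(\tau)=\lambda$ has exactly one solution in the disc. It is simple, it depends holomorphically on $\lambda$, and it satisfies $\tau=\zeta+b+\log(-\zeta)+O(1/|\zeta|)$. This defines $U_\lambda$ (for $H=h$) and $U^0_\lambda$ (for $H=h_0$).

For $\operatorname{Re}\lambda\ge0$ we have $|u_\lambda|\le|\lambda|G$, so Lemma 5.2 gives property 1. Property 2 follows from uniqueness, since the construction with $h_0$ commutes with complex conjugation.

**Step 4: comparison.** Let $\lambda\in\Omega\cap\Omega_0$, and let $\tau$, $W_0$ and $e_0$ be the data defining $U^0_\lambda=W_0+e_0$. Keep $\tau$ and $e_0$, but change the profile:
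$$
W=r^{-2}h(\tau+t),\qquad\tilde U=W+e_0,\qquad D=\tilde U-U^0_\lambda=e^{2\tau}q(\tau+t).
$$
Since $h$ solves the ODE,
$$
\mathcal F_\lambda(\tilde U)=E_h(e_0)-E_{h_0}(e_0)+O(|\lambda|\,|PD(0)|)\,\delta_0.
$$
The difference $E_h(e_0)-E_{h_0}(e_0)$ equals
$$
\mathcal E(h-h_0)_\tau+\tfrac14\big[PD\cdot P(W+W_0+2e_0)-D\,(W+W_0)\big]+\big[\Psi_3(P\tilde U)-\Psi_3(PU^0_\lambda)\big].
$$

By (5.5) and (5.8), $|D|+|PD|\preceq|\tau^2e^{2\tau}|$ and $|PD-D|\preceq r^{-2}|\tau^2e^{2\tau}|$. We now bound the three terms.

- The operator $\mathcal E$ annihilates $s\mapsto e^{2s}$. So at a given $x$ we may apply (5.8) to $e^{2\tau+2s}[q(\tau+s)-q(\tau+t(x))]$. By (5.5), the first term is $O(r^{-4}|\tau|^{3/2}|e^{2\tau}|)$.
- By (5.7), (5.8) and $\|e_0\|_{5/2}\preceq1/|\tau|$, the second term is $O(r^{-5/2}|\tau e^{2\tau}|)$.
- By (5.7) and the bound on $\Psi_3$, the third term is $O(r^{-4}(1+t)^2|e^{2\tau}|)$.

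Therefore $\|\mathcal F_\lambda(\tilde U)\|_{5/2}\preceq|\tau|^{3/2}|e^{2\tau}|$. Since $\mathcal F_\lambda(U_\lambda)=0$ and $\|\tilde U\|_2\le\varepsilon_0$, Lemma 5.2 gives (5.6). ∎

We also need to continue $u_\lambda$ along the rest of the imaginary axis.

**Lemma 5.5.** *For large $n$, $u_\lambda$ continues holomorphically to a neighbourhood of*
$$
\{|\operatorname{Re}\lambda|\le c_1n^{-1/2},\ \tfrac12n^{-1/5}\le|\operatorname{Im}\lambda|\le\pi\}.
$$
*There it satisfies $\|u_\lambda\|_2\preceq1$, and it is real when $\operatorname{Im}\lambda=\pm\pi$.*

*Proof.* Let $s_0=\mathbb E_0e^{-i(\operatorname{Im}\lambda)L}$. The probabilities of $L=1$ and $L=2$ are bounded below, so $|s_0|\le1-cn^{-2/5}$. The map $s\mapsto e^{-\lambda}\varphi(s)$ has Lipschitz constant bounded away from $1$ on the unit disc, and it moves $s_0$ by $O(n^{-1/2})$. It therefore has a unique fixed point $F$ in the open disc, which is holomorphic in $\lambda$ and real when $e^{-\lambda}$ is real. Define $u_\lambda$ by (2.2), and note that $|1-\varphi_x(F)|\le2\mathfrak h(x)$. ∎

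### 5.4 Inversion

*Proof of Proposition 5.1.* By Fourier inversion and conjugation symmetry,
$$
\pi_n(x)=\frac1\pi\operatorname{Im}\int_0^{-i\pi}e^{n\lambda}u_\lambda(x)\,d\lambda.
$$
Let $\mathcal C=\Omega\cap\Omega_0$. This is the arc $\zeta=-y+3iK$, with $y$ decreasing from $\infty$ to a value $y_n\sim\sqrt n/(\kappa c_1)$. Note that $y_n\asymp\ell$ and $y_n<\ell/2$.

The continuations in Lemmas 5.4 and 5.5 agree on their overlap, and they are bounded near $0$. So we may deform the path to follow $\mathcal C$, then descend the line $\operatorname{Re}\lambda=-c_1n^{-1/2}$, and then run horizontally to $-i\pi$. The vertical part contributes $O(r^{-2}e^{-c_1\sqrt n})$. The horizontal part is real.

Deforming $\mathcal C$ within $\Omega_0$ to a real segment followed by a vertical one gives, in the same way,
$$
\operatorname{Im}\int_{\mathcal C}e^{n\lambda}U^0_\lambda\,d\lambda=O(r^{-2}e^{-c_1\sqrt n}).
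$$
Subtract, and use $n\lambda=2\ell^2/\zeta$. Including the error (5.3), we obtain for the original offspring law
$$
\pi_n(x)=-\frac1{2\pi\sigma^2\kappa}\operatorname{Im}\int_{y_n}^\infty e^{2\ell^2/\zeta}\,(U_\lambda-U^0_\lambda)(x)\,\frac{dy}{\zeta^2}+O\big(r^{-2}(1+t)e^{-c_1\sqrt n}\big).\tag{5.12}
$$

**Proof of (5.1).** By (5.5) and (5.6), uniformly in $x$,
$$
\zeta^{-2}(U_\lambda-U^0_\lambda)=e^{2b+2\zeta}\big[iS(y-t)_+^2+O(y^{3/2})\big].
$$
Moreover, for $y\ge y_n$,
$$
2\ell^2/\zeta+2\zeta=-2\ell^2/y-2y+6iK(1-\ell^2/y^2)+O(1/\ell).
$$
The weight $e^{-2\ell^2/y-2y}$ has total mass asymptotic to $\sqrt{\pi\ell/2}\,e^{-4\ell}$. It concentrates on $y=\ell+O(\sqrt\ell)$, where the phase tends to $0$. Laplace's method gives (5.1) with $-S$ in place of $|S|$. Since $S\ne0$ and $\pi_n(0)\ge0$, we have $S<0$.

**Proof of (5.2).** Now $2\ell^2=pt^2$. Substitute $y=y_0-s$, where $y_0=t+\log t+b$. For fixed $s$,
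$$
\tau+t\to s+3iK,\qquad e^{2\ell^2/\zeta}\sim r^{-p}t^pe^{pb-p(s+3iK)}.
$$
By (5.6), also $r^2(U_\lambda-U^0_\lambda)\to(h-h_0)(s+3iK)$.

For domination, convexity of $1/y$ gives $|e^{2\ell^2/\zeta}|\preceq r^{-p}t^pe^{-p's}$, with $p'=2\ell^2/y_0^2=p+o(1)$. We have $t/|\zeta|\preceq1$, with constants now depending on the compact set containing $p$. For $s\ge0$ we have $r^2|U_\lambda-U^0_\lambda|\preceq1$. For $s\le0$, (5.5) and (5.6) give $r^2|U_\lambda-U_\lambda^0|\preceq(1+|s|)^4e^{2s}$.

Dominated convergence yields $\pi_n(x)=r^{-2-p}t^{p-2}(a(p)+o(1))$, locally uniformly in $p\in(0,2)$, where
$$
a(p)=-\frac{e^{pb}}{2\pi\sigma^2\kappa}\operatorname{Im}\int_{\operatorname{Im}s=3K}e^{-ps}(h-h_0)(s)\,ds.
$$
This function is real-analytic and nonnegative. By (5.5) it tends to infinity as $p\uparrow2$, so its zeros are isolated.

To see that it has no zeros, compare coefficients in $\mathbb E_xz^L=f(P\,\mathbb E_\cdot z^L(x))$. For $x\ne0$ this gives
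$$
\pi_n\ge f'(P\pi_0)\,P\pi_n+\tfrac12f''(P\pi_0)\sum_{0<k<n}P\pi_k\,P\pi_{n-k}.
$$
Here $f'(P\pi_0)\ge1-O(r^{-2})$ and $f''(P\pi_0)\to\sigma^2$ as $x\to\infty$. Iterate this inequality for $\lfloor r^2\rfloor$ steps of the walk, on the event that the walk stays within distance $r/2$ of $x$. This event has probability bounded below. We get
$$
\pi_n(x)\ge c\,r^2\sum_{n/3\le k\le2n/3}\min\pi_k\cdot\min\pi_{n-k},
$$
where the minima are over the ball of radius $r/2+1$ about $x$. Inserting the asymptotics just proved gives
$$
a(p)\ge c'\int_{p/3}^{2p/3}a(p_1)\,a(p-p_1)\,dp_1>0
$$
for some $c'>0$. ∎

*Proof of Theorems 1.1(b) and 1.2.* We have $d(4\ell)/dn=1/(\kappa\ell)$. Summing (5.1) over integers at least $n$ therefore multiplies it by $\kappa\ell$, up to a uniform $o(1)$ inside the bracket. This proves Theorem 1.2(a). Since $\ell=\pi\sqrt{n/8}/\sigma$ and $2b=2\gamma+\pi^2(2g_0+1)/(4\sigma^2)$, it also proves Theorem 1.1(b), with
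$$
A=|S|\,e^{2\gamma}\,(8\pi)^{-1/2}(\pi^2/8)^{7/4}.
$$

For Theorem 1.2(b), fix $p_1<2$ strictly above the compact set containing $p$, and split the sum over $k\ge n$ into three ranges.

- Over $n\le k\le p_1\kappa t^2$, summing (5.2) gives $(1+o(1))\,\kappa\,a(p)\,r^{-2-p}t^{p-1}$.
- For $p_1\kappa t^2<k\le2\kappa t^2$, note that $|e^{2\ell^2/\zeta}|$ decreases with $\ell$. So (5.12) and the domination above give $\pi_k(x)=O(r^{-2-p_1}t^{p_1-2})$. There are $O(t^2)$ such terms.
- The terms with $k>2\kappa t^2$ contribute $O(t^{7/2}r^{-4})$, by (5.1).

The last two contributions are negligible compared with the first. ∎
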